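\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathcal B}
\newcommand{\cc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Isoresonant surfaces and Sunada's theorem]{Isoresonant hyperbolic surfaces of infinite area and the converse of Sunada's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the inverse resonance problem for geometrically finite hyperbolic surfaces of infinite area, with or without cusps. Two such surfaces have the same resonances, with multiplicities, if and only if they arise from Sunada's construction. In particular, isoresonant surfaces have a common finite cover. The proof uses a splitting formula for the relative scattering determinant, which shows that the resonances determine the relative position of pairs of orthogeodesics.

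As a consequence, compact hyperbolic surfaces with nonempty geodesic boundary and the same length spectrum are commensurable. This answers the question of A. Reid for surfaces with boundary.
\end{abstract}

\section{Introduction}

This paper determines what the resonances of a hyperbolic surface of infinite area say about the surface. The surface may have cusps, and no genericity or arithmeticity is assumed. We show that the only ambiguity is the one found by T. Sunada, and that it is governed by a finite group attached to the surface.

Most positive answers to inverse spectral questions bound the size of an isospectral set without describing it. For closed surfaces of variable curvature, B. Osgood, R. Phillips and P. Sarnak proved that this set is compact \cite{OPS}. On a non-compact surface the resonances replace the eigenvalues. Compactness theorems in that setting are due to C. Aldana for conformal metrics with cusps \cite{Al}, to D. Borthwick and P. Perry for funnels \cite{BP}, and to P. Albin, C. Aldana and F. Rochon for both kinds of ends \cite{AAR}. Compactness for closed three-manifolds was obtained recently in \cite{LWZ}.

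In constant curvature the set is finite. This was proved by H. McKean for closed surfaces \cite{McK}, by W. M\"uller for surfaces of finite area \cite{Mu}, and by D. Borthwick, C. Judge and P. Perry for all geometrically finite surfaces \cite{BJP}. A generic closed hyperbolic surface is determined by its spectrum, by a theorem of S. Wolpert \cite{Wo}; see \cite{BLS} for recent variants. On the other hand, M.-F. Vign\'eras \cite{Vi} and Sunada \cite{Su} constructed isospectral surfaces that are not isometric. Sunada's method also gives isoresonant surfaces of infinite area \cite{GZ,BD}.

Both constructions produce surfaces with a common finite cover. A. Reid proved that this is forced for arithmetic surfaces \cite{Re1}, and asked whether isospectral hyperbolic surfaces are always commensurable; see \cite{Re2}, and \cite{PR} for arithmetic locally symmetric spaces. A stronger question is whether Sunada's theorem has a converse. H. Pesce proved a generic converse, for variable metrics on a fixed common cover \cite{Pe}. To our knowledge, neither question had been answered for a whole class of non-arithmetic hyperbolic surfaces. We answer both in infinite area.\\

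{\bf Theorem \ref{thm:main}.} \textit{Let $M_1$ and $M_2$ be connected, orientable, geometrically finite hyperbolic surfaces of infinite area and negative Euler characteristic. Then $M_1$ and $M_2$ are isoresonant if and only if they form a Sunada pair. In particular, isoresonant surfaces are commensurable.}\\

Sunada pairs are defined in Definition \ref{def:sunada}. The theorem reduces the list of all surfaces isoresonant to a given one to a computation in a finite group (Corollary \ref{cor:class}). It also settles the two questions for the length spectrum of compact surfaces with geodesic boundary (Corollary \ref{cor:length}).

The theorem has one essential restriction: there must be at least one funnel. Our method does not reach closed surfaces, or the surfaces of finite area studied in \cite{Mu,Al}. Their scattering operator is a finite matrix, and it does not contain the operator that we use.\\

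The difficulty is that the resonances give the lengths of the closed geodesics as an unlabelled list. We obtain labels from the scattering operator. In Section \ref{sec:split} we write the relative scattering determinant in terms of $\det(I+\cos(\pi s)K(s))$, where $K(s)$ is a sum over the geodesic arcs orthogonal to the boundary of the convex core. Since $\cos \pi s$ vanishes at the half-integers, the resonances determine each trace $\tr K(s)^k$ separately. In Section \ref{sec:pairs} we show that $\tr K(s)^2$ is the Laplace transform of a piecewise analytic function. The complex singularities of this function record the lengths of two arcs and the distances between their endpoints. In Section \ref{sec:comm} these data become an identity between characteristic functions of Fuchsian groups, from which the theorem follows.

We rely on the scattering theory of L. Guillop\'e and M. Zworski \cite{GZ}. The special role of the half-integers appears in work of C. Guillarmou \cite{Gu}, who expressed the determinants of the conformal powers of the Laplacian on the boundary through the Selberg zeta function. In the case without cusps, his formula corresponds to the constant term of our expansion in $\cos\pi s$. The lengths of orthogeodesics were introduced as an invariant by A. Basmajian \cite{Ba}.

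\section{Surfaces with funnels, resonances, and relative determinants}
\label{sec:prelim}

Let $G$ be the full isometry group of the upper half-plane $\HH$, and let $G^+=\mathrm{PSL}_2(\R)$. By a \emph{surface} we mean a quotient $M=\Gamma\backslash\HH$ of infinite area, where $\Gamma\subset G^+$ is discrete, finitely generated, torsion free and non-abelian. It decomposes as
$$M=M_0\cup F_1\cup\dots\cup F_n\cup Z_1\cup\dots\cup Z_m,\qquad n\ge1,\quad m\ge 0.$$
Here $M_0$ is compact, and the funnels and the cusps are
\begin{align*}
F_j&=[0,\infty)\times\R/\ell_j\Z,& &dr^2+\cosh^2 r\,d\sigma^2,\\
Z_k&=[1,\infty)\times\R/\Z,& &y^{-2}(dy^2+dx^2).
\end{align*}
We identify $\Sigma=\bigsqcup_j\R/\ell_j\Z$ both with the union of the closed geodesics $\partial F_j$ and with the boundary at infinity of the funnels.

Let $\B$ be the set of lifts of the geodesics $\partial F_j$ to $\HH$. These lines bound the convex hull of the limit set of $\Gamma$. They form a locally finite family, and any two of them are at positive distance. We orient each line so that the hull lies on its left, and we let $\sigma$ increase in that direction.

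An \emph{orthogeodesic} $b$ is the $\Gamma$-class of an ordered pair $(L,L')$ of distinct lines of $\B$. We write $d_b$ for the length of the common perpendicular, and $p_b,q_b\in\Sigma$ for its feet on $L$ and $L'$. The series $\sum_b e^{-sd_b}$ converges for $\Re s>1$.

The resolvent $R(s)=(\Delta-s(1-s))^{-1}$ of the positive Laplacian continues meromorphically to $\C$ as a map $C_c^\infty(M)\to C^\infty(M)$. Its poles are the \emph{resonances}, and we count them with multiplicity as in \cite{GZ,Bo}. Let $P(s)$ be the canonical product over the resonances, an entire function of finite order. Two surfaces are \emph{isoresonant} if they have the same $P(s)$.

\begin{definition}\label{def:sunada}
Two subgroups $\Gamma_1,\Gamma_2$ of finite index in a group $\Gamma^*$ are almost conjugate if the permutation representations of $\Gamma^*$ on $\Gamma_1\backslash\Gamma^*$ and on $\Gamma_2\backslash\Gamma^*$ have the same character. Two surfaces form a Sunada pair if they are isometric to $\Gamma_1\backslash\HH$ and $\Gamma_2\backslash\HH$, where $\Gamma_1,\Gamma_2$ are almost conjugate subgroups of a discrete group $\Gamma^*\subset G$.
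\end{definition}

The group $\Gamma^*$ may contain rotations and reflections. Dividing by a normal subgroup of finite index contained in $\Gamma_1\cap\Gamma_2$, one recovers the formulation with a finite group used in \cite{Su}.

The scattering operator
$$S(s)=\begin{pmatrix}S^{ff}(s)&S^{fc}(s)\\ S^{cf}(s)&C(s)\end{pmatrix}$$
acts on $C^\infty(\Sigma)\oplus\C^m$. Its kernel is the boundary value of $(2s-1)R(s;z,z')$, after division in each variable by $(2e^{-r})^s$ in a funnel and by $y^{1-s}$ in a cusp. Let $S_F(s)$ and $P_F(s)$ be the corresponding objects for the disjoint union of the funnels, with Dirichlet conditions at $r=0$. The zeros of $P_F$ are the points $-1-2k+2\pi i l/\ell_j$, with $k\ge0$, $l\in\Z$ and $1\le j\le n$, each counted twice.

We use the following results from \cite{GZ}; see also \cite{Bo,BJP}. Throughout, $Q(s)$ denotes a polynomial, which may change from line to line.

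\begin{theorem}[Guillop\'e--Zworski]\label{thm:GZ}
We have $S(s)S(1-s)=I$. The operator $(S_F(s)^{-1}\oplus I)S(s)-I$ is smoothing and meromorphic in $s$, with poles of finite rank. The relative scattering determinant satisfies
$$\tau(s):=\det\big((S_F(s)^{-1}\oplus I)S(s)\big)=e^{Q(s)}\,\frac{P(1-s)}{P(s)}\,\frac{P_F(s)}{P_F(1-s)}.$$
\end{theorem}

By a \emph{Dirichlet series} we mean a finite or infinite sum $\sum a_ie^{-sd_i}$ with real $a_i$ and $d_i$, having finitely many $d_i$ below any bound, and converging absolutely for large $\Re s$. The reciprocal of a nonzero Dirichlet series is again a Dirichlet series.

\section{Splitting formula}
\label{sec:split}

\subsection{The scattering operator as a sum over arcs}

Let $S_0(s)$ and $S_1(s)$ act on each circle of $\Sigma$ by convolution with the periodizations of $|2\sinh(\sigma/2)|^{-2s}$ and $(2\cosh(\sigma/2))^{-2s}$. The first is defined by analytic continuation from $0<\Re s<1/2$. By Euler's beta integral, their eigenvalues on $e^{i\nu\sigma}$ are
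$$\frac{\cosh\pi\nu}{\cos\pi s}\,\frac{\Gamma(s+i\nu)\Gamma(s-i\nu)}{\Gamma(2s)}\qquad\text{and}\qquad\frac{\Gamma(s+i\nu)\Gamma(s-i\nu)}{\Gamma(2s)}.$$
Therefore
\begin{equation}\label{eq:ratio}
S_0(s)^{-1}S_1(s)=\cos(\pi s)\,W,
\end{equation}
where $W$ is the Fourier multiplier $\sech\pi\nu$. On $\R/\ell\Z$ it is convolution with
$$W_\ell(\sigma)=\frac1{2\pi}\sum_{k\in\Z}\sech\frac{\sigma-k\ell}{2}.$$
This function is even, meromorphic, and bounded on closed substrips of $|\Im\sigma|<\pi$. Its poles on the line $\Im\sigma=\pi$ are the points of $\ell\Z+i\pi$. They are simple and all have residue $1/(\pi i)$.

The cusps will contribute terms that look like degenerate orthogeodesics, so we treat the two together. A \emph{virtual arc} $b$ is a number $d_b\in\R$ together with two points $p_b,q_b\in\Sigma$. An \emph{arc} is an orthogeodesic or a virtual arc. We put
$$\mathsf M_b=\begin{pmatrix}A_b&B_b\\B_b&A_b\end{pmatrix},\qquad
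(A_b,B_b)=\begin{cases}(\cosh\frac{d_b}2,\ \sinh\frac{d_b}2)&\text{for an orthogeodesic},\\[2pt]
(\frac12e^{d_b/2},\ \frac12e^{d_b/2})&\text{for a virtual arc}.\end{cases}$$
Let $\mathbf v(\eta)$ be the column vector $(e^{\eta/2},e^{-\eta/2})$. Define $\omega_b>0$ and $k_b$ on $\R$ by
\begin{equation}\label{eq:Mb}
\mathsf M_b\mathbf v(\eta)=\omega_b(\eta)^{-1/2}\,\mathbf v(k_b(\eta)).
\end{equation}
For an orthogeodesic this gives
$$\tanh\frac{k_b}2=e^{-d_b}\tanh\frac\eta2,\qquad \omega_b=k_b'=\frac1{\cosh d_b+\sinh d_b\cosh\eta}.$$
For a virtual arc it gives $k_b=0$ and $\omega_b=e^{-d_b}\sech^2(\eta/2)$. Finally, let $T_b(s)$ be the map from functions to measures on $\Sigma$ given by
$$\int_\Sigma\varphi\;T_b(s)f=\int_\R\varphi(p_b-k_b(\eta))\,\omega_b(\eta)^s\,f(q_b+\eta)\,d\eta .$$

\begin{lemma}\label{lem:images}
Let $\cc(s)=\sqrt\pi\,\Gamma(s-\frac12)/\Gamma(s)$. For $\Re s>1$,
\begin{gather*}
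S^{ff}=\cc^{-1}\Big(S_0+S_1\sum_b T_b\Big),\qquad S_F=\cc^{-1}(S_0-S_1),\\
S^{fc}=S_1E,\qquad S^{cf}=(S^{fc})^t,\qquad C=\cc\,C_0 .
\end{gather*}
The sum runs over the orthogeodesics. The entries of $C_0(s)$ are Dirichlet series. Each of the $m$ columns of $E(s)$ is a series of point masses $\sum_e e^{-sd_e}\delta_{p_e}$ on $\Sigma$, where $\sum_e e^{-sd_e}$ is a Dirichlet series.
\end{lemma}

\begin{proof}
For $\Re s>1$ the resolvent kernel is the sum of the $\Gamma$-translates of the kernel $R_\HH$ of the half-plane. As $z,z'$ tend to distinct real points,
$$(2s-1)R_\HH(s;z,z')\sim\cc(s)^{-1}(yy')^s|z-z'|^{-2s}.$$
Place a line $L\in\B$ on the imaginary axis, with the hull on its left. The interval at infinity behind $L$ is $\{x=e^\sigma\}$, and $2e^{-r}\sim y/x$ near it.

Omit the factor $\cc^{-1}$. A point $e^{\sigma'}$ of the same interval contributes $|2\sinh\frac{\sigma-\sigma'}2|^{-2s}$, and the sum over the stabilizer of $L$ gives $S_0$. The mirror point $-e^{\sigma'}$ contributes $(2\cosh\frac{\sigma-\sigma'}2)^{-2s}$. Subtracting this image gives the formula for $S_F$.

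The interval behind another line $L'\in\B$ lies in the negative axis. Let $b$ be the class of $(L,L')$. The point of this interval with coordinate $q_b+\eta$ is $-e^h$, where $h=p_b-k_b(\eta)$. Indeed, translation along the common perpendicular multiplies $\tanh(\eta/2)$ by $e^{-d_b}$, and the two lines have opposite orientations. This point contributes $(2\cosh\frac{\sigma-h}2)^{-2s}|dh/d\eta|^s$, which is the kernel of $S_1T_b$.

When $z'$ tends to a cusp we obtain the Eisenstein series $\sum_\xi(a_\xi y|z-\xi|^{-2})^s$. Here $\xi=-e^p$ runs over the parabolic points of that cusp, and $a_\xi$ is the diameter of the horoball at $\xi$. The boundary value of one term is $(a_\xi/|\xi|)^s(2\cosh\frac{\sigma-p}2)^{-2s}$, which gives $S^{fc}$. The formula for $S^{cf}$ follows from the symmetry of the resolvent. The formula for $C$ is the usual expression for the constant terms of Eisenstein series.
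\end{proof}

If there are no cusps we set $\det C_0=1$.

\begin{lemma}\label{lem:C0}
The Dirichlet series $\det C_0(s)$ is not zero.
\end{lemma}

\begin{proof}
By \eqref{eq:ratio} and Lemma \ref{lem:images},
$$S_F^{-1}S^{ff}=(I-\cos(\pi s)W)^{-1}\Big(I+\cos(\pi s)W\sum_bT_b\Big).$$
All $d_b$ are positive, so this operator is invertible for large real $s\notin\frac12\Z$. By the analytic Fredholm theorem, $S^{ff}(1-s)$ is injective for $s$ outside a discrete subset of $\C$.

For such $s$, suppose that $C(s)v=0$. Then $S(s)(0,v)=(f,0)$ for some $f$, and hence $S(1-s)(f,0)=(0,v)$. This gives $S^{ff}(1-s)f=0$, so $f=0$ and $v=0$.
\end{proof}

\subsection{Splitting formula for the relative determinant}

By Lemma \ref{lem:C0} the entries of $C_0^{-1}$ are Dirichlet series. Expanding them, we can write
\begin{equation}\label{eq:K}
K(s):=W\Big(\sum_{\text{orthogeodesics}}T_b-E\,C_0^{-1}E^tS_1\Big)=\sum_b\varepsilon_b\,WT_b(s).
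\end{equation}
The last sum runs over all orthogeodesics, with $\varepsilon_b=1$, and over a family of virtual arcs, with real coefficients $\varepsilon_b$. The series $\sum_b|\varepsilon_b|e^{-sd_b}$ is a Dirichlet series.

There is $\delta>0$ such that $\omega_b(\eta)\le e^{-d_b}(1+\delta\sinh^2\frac\eta2)^{-1}$ for all these arcs. Hence in some half-plane $\Re s\ge s_0$ the kernel of $K(s)$, and each of its derivatives in the first variable, is $O(e^{a\Re s})$ for a constant $a$. So $K(s)$ is a holomorphic family of trace class operators on $L^2(\Sigma)$, and
\begin{equation}\label{eq:bound}
\|K(s)\|_1=O(e^{a\Re s}),\qquad \Re s\ge s_0,
\end{equation}
uniformly in $\Im s$. If $m=0$ we may take $a<0$.

\begin{theorem}\label{thm:split}
Let $Z_\partial(s)=\prod_{j}\prod_{k\ge0}(1-e^{-(s+k)\ell_j})^2$. For $\Re s\ge s_0$,
$$\cc(s)^m\,\frac{\det C_0(s)}{Z_\partial(s)}\,\det\big(I+\cos(\pi s)K(s)\big)=e^{Q(s)}\,\frac{P(1-s)}{P(s)}.$$
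\end{theorem}

\begin{proof}
Take the Schur complement of the block $C(s)$. By Lemma \ref{lem:images} and \eqref{eq:ratio},
$$\tau(s)=\det C(s)\,\frac{\det(I+\cos(\pi s)K(s))}{\det(I-\cos(\pi s)W)}.$$
The denominator is the product of the factors $1-\cos\pi s/\cosh\pi\nu$ over $\nu\in2\pi\Z/\ell_j$ and over $j$. It is entire of finite order. For each $j$ it has double zeros at the points of $2\Z+2\pi i\Z/\ell_j$, and there are no others. By Hadamard's theorem it equals $e^{Q(s)}P_F(1-s)P_F(s-1)$. In the same way, $Z_\partial(s)=e^{Q(s)}P_F(s)P_F(s-1)$. Now apply Theorem \ref{thm:GZ}.
\end{proof}

\begin{proposition}\label{prop:traces}
If $M_1$ and $M_2$ are isoresonant, then $\tr K_1(s)^k=\tr K_2(s)^k$ for all $k\ge1$ and all $s$ with large real part.
\end{proposition}

\begin{proof}
Let $\Theta_i$ be the nonzero Dirichlet series $\det C_0/Z_\partial$ of $M_i$. Write
$$\det(I+zK_i(s))=\sum_{k\ge0}D_{i,k}(s)z^k,\qquad D_{i,0}=1.$$
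Theorem \ref{thm:split} gives
\begin{equation}\label{eq:compare}
\cc^{m_1}\Theta_1\sum_kD_{1,k}\cos^k\pi s=e^{Q}\,\cc^{m_2}\Theta_2\sum_kD_{2,k}\cos^k\pi s .
\end{equation}
All factors other than $e^Q$ are real for real $s$, so $\Im Q$ is constant on $\R$. At large half-integers both sums equal $1$. Along these points $e^{Q(s)}$ is therefore asymptotic to a nonzero constant times $s^{(m_2-m_1)/2}e^{a's}$, for some real $a'$. It follows that $m_1=m_2$ and that $e^{Q(s)}$ is a constant multiple of $e^{a's}$.

Put $H_k=\Theta_1D_{1,k}-e^Q\Theta_2D_{2,k}$. Then \eqref{eq:compare} says that $\sum_kH_k(s)\cos^k\pi s=0$. Suppose that $H_k$ is the first coefficient that is not identically zero. After dividing by $\cos^k\pi s$, we see that $H_k$ vanishes at all large half-integers. By \eqref{eq:bound}, $e^{-a''s}H_k(s)$ is bounded and holomorphic in a right half-plane for some $a''$. Its zeros violate the Blaschke condition, so $H_k=0$, a contradiction.

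Thus all $H_k$ vanish. The case $k=0$ gives $\Theta_1=e^Q\Theta_2$, and then $D_{1,k}=D_{2,k}$ for every $k$. These coefficients determine the traces of the powers.
\end{proof}

\section{Pairs of orthogeodesics}
\label{sec:pairs}

We now decode $\tr K(s)^2$. The information it contains is the following.

\begin{definition}
A configuration of $M$ is a triple $(L_0,L_1,g)$ with $L_0,L_1\in\B$ and $g\in\Gamma$, such that $L_1$ is different from $L_0$ and from $gL_0$.
\end{definition}

Let $d$ and $d'$ be the lengths of the perpendiculars from $L_1$ to $L_0$ and from $L_1$ to $gL_0$. Let $z$ be the coordinate of the first foot on $L_1$ minus that of the second. Let $z'$ be the coordinate, on $gL_0$, of the image under $g$ of the first foot on $L_0$, minus that of the second foot.

The numbers $(d,d',z,z')$ depend only on the triple, because each line is oriented by having the adjacent line of the triple on its left. They determine the triple up to the action of $G^+$, which is by conjugation on $g$. An element of $G\setminus G^+$ changes them to $(d,d',-z,-z')$.

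The $\Gamma$-classes of configurations correspond bijectively to the following data: two orthogeodesics $b,c$ going from one circle $\R/\ell\Z$ of $\Sigma$ to one circle $\R/\ell'\Z$, possibly the same, and two real numbers
$$z\in p_b-p_c+\ell\Z,\qquad z'\in q_b-q_c+\ell'\Z.$$
Exchanging $b$ and $c$, or reversing both, shows that the number of classes with given invariants is unchanged by
\begin{equation}\label{eq:sym}
(d,d',z,z')\mapsto(d',d,-z,-z'),\qquad (d,d',z,z')\mapsto(d,d',z',z).
\end{equation}
The numbers
$$\alpha=\cosh\tfrac d2\cosh\tfrac{d'}2,\qquad\beta=\sinh\tfrac d2\sinh\tfrac{d'}2$$
determine the unordered pair $\{d,d'\}$. Let $N(\alpha,\beta;z,z')$ be the number of $\Gamma$-classes of configurations with these values of $\alpha,\beta,z,z'$. It is finite.

\begin{proposition}\label{prop:N}
Isoresonant surfaces have the same function $N$.
\end{proposition}

We first compute the terms of $\tr K^2$. Given $\alpha\ge\beta>0$, periods $\ell,\ell'>0$ and $x,x'\in\R$, define for $y>\alpha+\beta$
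\begin{equation}\label{eq:f}
f(y)=\int_0^{\pi/2}\frac{W_\ell(v+w-x)\,W_{\ell'}(v-w-x')}{\sqrt{(\alpha+R^2\cos^2\phi)(\beta+R^2\sin^2\phi)}}\,d\phi,
\end{equation}
where
\begin{equation}\label{eq:vw}
y=\alpha+\beta+2R^2,\qquad v=2\arsinh\frac{R\cos\phi}{\sqrt\alpha},\qquad w=2\arsinh\frac{R\sin\phi}{\sqrt\beta}.
\end{equation}
The function $f$ is real analytic. We attach to it a \emph{profile} $F(t)=2J(t)\,y'(t)f(y(t))$, which can be of two types:
\begin{align*}
\text{type I:}&\quad y(t)=\cosh(t/2),\quad J(t)=(1-e^{-t})^{-1},\quad\alpha>\beta;\\
\text{type II:}&\quad y(t)=e^{t/2}/2,\qquad\ J(t)=1.
\end{align*}

\begin{lemma}\label{lem:trace}
Let $b,c$ be arcs from $\R/\ell\Z$ to $\R/\ell'\Z$, and let $\bar c$ be $c$ with its two feet exchanged. Put $\alpha=A_bA_c$, $\beta=B_bB_c$, $x=p_b-p_c$ and $x'=q_b-q_c$. Then
$$\tr(WT_bWT_{\bar c})=\int_{d_b+d_c}^\infty e^{-st}\,(F_1+F_2+F_3+F_4)(t)\,dt.$$
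Here the $F_i$ are the profiles with parameters $\alpha,\beta$ and, respectively,
$$(\ell,x;\ell',x'),\quad(\ell,-x;\ell',-x'),\quad(\ell',x';\ell,x),\quad(\ell',-x';\ell,-x).$$
They are of type I if $b$ and $c$ are both orthogeodesics, and of type II otherwise.
\end{lemma}

\begin{proof}
Write the two integration variables as $p_c+\eta_1$ and $q_b-\eta_2$. Since $W_\ell$ and $\omega_b$ are even and $k_b$ is odd, the trace equals
$$\int_{\R^2}W_\ell(u_1-x)\,W_{\ell'}(u_2-x')\,\big(\omega_b(\eta_2)\omega_c(\eta_1)\big)^s\,d\eta_1d\eta_2,$$
where $u_1=\eta_1-k_b(\eta_2)$ and $u_2=\eta_2-k_c(\eta_1)$. Define $t$ by $e^{-t}=\omega_b(\eta_2)\omega_c(\eta_1)$; its minimum is $d_b+d_c$. The maps $k_b,k_c$ are strict contractions, so $\eta\mapsto u$ is a diffeomorphism of $\R^2$. Its Jacobian is $1-k_b'k_c'=1/J(t)$.

Let $\mathsf D(u)=\operatorname{diag}(e^{u/2},e^{-u/2})$. By \eqref{eq:Mb}, $\mathbf v(\eta_1)$ is an eigenvector of the matrix $\mathsf D(u_1)\mathsf M_b\mathsf D(u_2)\mathsf M_c$ with eigenvalue $e^{t/2}$. This matrix has determinant $1$ if both arcs are orthogeodesics, and $0$ otherwise. Taking half of its trace gives, in both cases,
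\begin{equation}\label{eq:y}
y(t)=\alpha\cosh\frac{u_1+u_2}2+\beta\cosh\frac{u_1-u_2}2 .
\end{equation}
Set $u_1=v+w$ and $u_2=v-w$. Then \eqref{eq:vw}, with $0\le\phi<2\pi$, parametrizes the level curves of \eqref{eq:y}, and
$$du_1\,du_2=\frac{2\,dy\,d\phi}{\sqrt{(\alpha+R^2\cos^2\phi)(\beta+R^2\sin^2\phi)}}.$$
The four quadrants in $\phi$ give the four profiles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:N}]
By \eqref{eq:K} and Lemma \ref{lem:trace}, $\tr K_1(s)^2-\tr K_2(s)^2$ is the absolutely convergent Laplace transform of a locally finite sum
$$\sum_\lambda\one_{(\lambda,\infty)}(t)\,G_\lambda(t).$$
Here $G_\lambda$ is the finite linear combination of profiles coming from the pairs of arcs, on either surface, with $d_b+d_c=\lambda$. By Proposition \ref{prop:traces} the sum vanishes almost everywhere. Each $G_\lambda$ is real analytic on $(\lambda,\infty)$, and the values of $\lambda$ form a discrete set that is bounded below. By induction on $\lambda$, every $G_\lambda$ vanishes identically.

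The profiles of type I come exactly from the pairs of orthogeodesics. They have coefficient $+1$ for $M_1$ and $-1$ for $M_2$. For these pairs $\alpha+\beta=\cosh(\lambda/2)$, so all pairs with given $(\alpha,\beta)$ belong to the same $G_\lambda$. Apply Lemma \ref{lem:indep} below to $G_\lambda$. By \eqref{eq:sym}, the sum \eqref{eq:comb} in that lemma equals $4(N_1-N_2)(\alpha,\beta;z,z')$. Hence $N_1=N_2$.
\end{proof}

It remains to prove that the profiles are independent. We do this by locating the singularities of $f$ on the imaginary axis.

\begin{lemma}\label{lem:sing}
There is $Y_0$ such that $f$ continues holomorphically to the region $\Re y>0$, $\Im y\ge0$, $|y|>Y_0$. For $Y>Y_0$ define $z>0$ and $u^*(z)\in\R$ by
\begin{equation}\label{eq:Yz}
Y^2=2\alpha\beta\cosh z-\alpha^2-\beta^2,\qquad u^*(z)=\log\frac{\beta e^z-\alpha}{\alpha e^z-\beta}.
\end{equation}
Then, as $y\to iY$ non-tangentially in this region,
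$$(y-iY)^{1/2}f(y)\longrightarrow\kappa\,\one_{x+\ell\Z}(z)\,W_{\ell'}(u^*(z)-x'),$$
where $\kappa\ne0$ depends only on $\alpha$, $\beta$ and $Y$.
\end{lemma}

\begin{proof}
Substitute $\tan\phi=e^\xi$ in \eqref{eq:f}, so that $d\phi=d\xi/(2\cosh\xi)$. Fix $\epsilon=1/100$. For $|\Im\xi|\le\epsilon$ the arguments of $\cos\phi$ and $\sin\phi$ are at most $\epsilon$ in absolute value, and their sum is $-\arg\cosh\xi$. We also use that $\Im\arsinh\zeta$ lies between $0$ and $\arg\zeta$ when $\Re\zeta>0$.

For real $R>0$ these facts allow us to move the contour to
$$\xi=r+i\epsilon\tanh r,\qquad r\in\R .$$
On this contour $\arg\cosh\xi\ge0$, with a positive lower bound on each set $|r|\ge r_0>0$.

Now let $R$ be complex, with $\theta=\arg R$ in $[0,\pi/3]$. If $\theta<\epsilon$, then $|\Im(v\pm w)|\le8\epsilon$. Otherwise $\Im v$ and $\Im w$ are nonnegative, and
\begin{equation}\label{eq:im}
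0\le\Im(v+w)\le4\theta-2\arg\cosh\xi,\qquad|\Im(v-w)|\le2\theta+2\epsilon<\pi .
\end{equation}
So $f$ is holomorphic for $0\le\theta<\pi/4$. Moreover, for each $r_0>0$ there is a small $\delta>0$ such that the part of the integral over $|r|\ge r_0$ is holomorphic for $0\le\theta<\pi/4+\delta$. This sector contains all large $y$ in the closed first quadrant. We are left with the part over $|r|\le r_0$, and we fix $r_0$ small.

For complex $\xi$ with $|\xi|\le2r_0$ and for large $|R|$ we have
\begin{align*}
u_1:=v+w&=2\log\frac{2R^2}{\sqrt{\alpha\beta}}-2\log\cosh\xi+O(|R|^{-2}),\\
u_2:=v-w&=\log\frac\beta\alpha-2\xi+O(|R|^{-2}).
\end{align*}
Thus $u_1$ has a nondegenerate critical point in $\xi$ at distance $O(|R|^{-2})$ from $0$. Let $U$ be the critical value, and let $u_2^*$ be the value of $u_2$ at that point. There the derivative of the right side of \eqref{eq:y} with respect to $u_2$ vanishes. This gives
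\begin{equation}\label{eq:crit}
y^2=\alpha^2+\beta^2+2\alpha\beta\cosh U,\qquad e^{u_2^*}=\frac{\alpha+\beta e^U}{\alpha e^U+\beta}.
\end{equation}
Since $\Im U=4\theta+O(|R|^{-2})$, the condition $\Re y>0$ corresponds to $\Im U<\pi$. The point $y=iY$ corresponds to $U=z+i\pi$, and there $u_2^*=u^*(z)$.

By the holomorphic Morse lemma there is a coordinate $\zeta$, depending holomorphically on $R$, with
$$u_1=U-\zeta^2,\qquad\zeta=\sqrt{2\log\cosh\xi}+O(|R|^{-2}).$$
The ends $\zeta_+$ and $\zeta_-$ of the contour lie in the open first and third quadrants, and $\Im\zeta^2\ge-O(|R|^{-2})$ along it. For $\theta<\pi/4-\delta$ and large $|R|$, we can therefore replace the contour by the broken line from $\zeta_-$ to $0$ to $\zeta_+$ without crossing a pole. The remaining part of $f$ becomes
\begin{equation}\label{eq:local}
\int_{\zeta_-}^{\zeta_+}W_\ell(U-\zeta^2-x)\,W_{\ell'}(u_2-x')\,j(\zeta,R)\,d\zeta .
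\end{equation}
Here $j$ is holomorphic, has no zeros, and depends only on $\alpha$ and $\beta$. On the broken line $\Im\zeta^2>0$ except at $\zeta=0$. Hence \eqref{eq:local} is holomorphic as long as $\Im U<\pi$. This proves the first assertion.

Let $U=z+i\pi+\varrho$, where $\varrho\to0$ non-tangentially in the lower half-plane. If $z\notin x+\ell\Z$, the integrand in \eqref{eq:local} stays bounded. If $z\in x+\ell\Z$, its first factor is $(\pi i)^{-1}(\varrho-\zeta^2)^{-1}+O(1)$. The poles $\pm\sqrt\varrho$ lie on opposite sides of the broken line, so
$$\int_{\zeta_-}^{\zeta_+}\frac{d\zeta}{\varrho-\zeta^2}=-\frac\pi{\sqrt{-\varrho}}+O(1).$$
Replacing the other two factors by their values at $\zeta=0$ changes \eqref{eq:local} by $O(\log|\varrho|^{-1})$. Finally, by \eqref{eq:crit}, $\varrho/(y-iY)$ has a nonzero limit that depends only on $\alpha$, $\beta$ and $Y$.
\end{proof}

\begin{lemma}\label{lem:indep}
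Let $F_i$ be finitely many profiles, with parameters $\alpha_i,\beta_i$ and $(\ell_i,x_i;\ell_i',x_i')$. Suppose that $\sum_i\varepsilon_iF_i(t)=0$ for all large real $t$. Given $\alpha>\beta>0$, let $I$ be the set of indices of type I with $(\alpha_i,\beta_i)=(\alpha,\beta)$. Then for all $z,z'\in\R$,
\begin{equation}\label{eq:comb}
\sum_{i\in I}\varepsilon_i\,\one_{x_i+\ell_i\Z}(z)\,\one_{x_i'+\ell_i'\Z}(z')=0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sing}, the relation continues to the half-strip where $\Re t$ is large and $0\le\Im t<\pi$. At a boundary point $t_0+i\pi$ we have $y=iY$, with $Y=\sinh(t_0/2)$ for type I and $Y=e^{t_0/2}/2$ for type II. Call $t_0$ \emph{singular} for $i$ if the number defined by \eqref{eq:Yz} for $F_i$ belongs to $x_i+\ell_i\Z$.

Fix $i_0\in I$. Let $z=x_{i_0}+k\ell_{i_0}$ with $k\to+\infty$, and let $t_0(z)$ be the corresponding singular point. We claim that for $i\notin I$, the set of $k$ for which $t_0(z)$ is singular for $i$ has density zero.

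Let $\tilde z$ be the number defined by \eqref{eq:Yz} for $F_i$ at $t_0(z)$. Then $\tilde z-z$ tends to $\log(\alpha\beta/\alpha_i\beta_i)$. If $\ell_i/\ell_{i_0}$ is irrational, the claim follows from equidistribution modulo $\ell_i$.

Suppose that the ratio is rational and that there are infinitely many such $k$. For these, $\tilde z-z$ lies in a discrete set, so it is eventually equal to its limit. Put $X=e^z$. The two Laurent polynomials
$$\Pi=\alpha\beta\,(X+X^{-1})-\alpha^2-\beta^2,\qquad\Pi_i=\alpha\beta X+\frac{\alpha_i^2\beta_i^2}{\alpha\beta X}-\alpha_i^2-\beta_i^2$$
then give the two values of $Y^2$ for infinitely many $X$. If $i$ is of type I, this forces $\Pi=\Pi_i$. Hence $(\alpha_i,\beta_i)=(\alpha,\beta)$, contrary to $i\notin I$. If $i$ is of type II, it forces $4\Pi=4\Pi_i-2+(4\Pi_i)^{-1}$. This is impossible, because $1/\Pi_i$ is not a Laurent polynomial. The claim is proved.

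Let $I(z)=\{i\in I:z\in x_i+\ell_i\Z\}$. Multiply the relation by $(t-t_0-i\pi)^{1/2}$ and let $t\to t_0+i\pi$ vertically. By Lemma \ref{lem:sing}, for all $k$ outside a set of density zero,
\begin{equation}\label{eq:rel}
\sum_{i\in I(z)}\varepsilon_i\,W_{\ell_i'}(u-x_i')=0\qquad\text{at }u=u^*(z).
\end{equation}
Two progressions with incommensurable periods have at most one common point. Thus, for large $k$, the set $I(z)$ depends only on $k$ modulo a fixed integer. Since $\alpha>\beta$, the points $u^*(z)$ are distinct, and they converge to $\log(\beta/\alpha)$. So on each residue class \eqref{eq:rel} holds identically in $u$. Taking the residue at $u=z'+i\pi$ gives \eqref{eq:comb}. As $i_0$ was arbitrary, \eqref{eq:comb} holds for all $z'$ and all sufficiently large $z$.

For a general $z$, split $I$ according to the commensurability class of $\ell_i$. Let $\ell^*$ be a common multiple of the periods in one class. For large $k$, the set $I(z+k\ell^*)$ consists exactly of the elements of $I(z)$ in that class. Hence each class contributes zero to \eqref{eq:comb}.
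\end{proof}

\section{Commensurability and the converse of Sunada's theorem}
\label{sec:comm}

We will use a lemma of B. H. Neumann \cite{Ne}: \emph{a group is not a finite union of cosets of subgroups of infinite index.}

\begin{theorem}\label{thm:main}
Let $M_1$ and $M_2$ be connected, orientable, geometrically finite hyperbolic surfaces of infinite area and negative Euler characteristic. Then $M_1$ and $M_2$ are isoresonant if and only if they form a Sunada pair. In particular, isoresonant surfaces are commensurable.
\end{theorem}

\begin{proof}
That Sunada pairs are isoresonant is known, and we recall the argument. Functions on $\Gamma_i\backslash\HH$ are the same as $\Gamma^*$-equivariant maps $\HH\to\C[\Gamma_i\backslash\Gamma^*]$. A unitary equivalence of the two representations gives a unitary operator that intertwines the Laplacians and preserves smoothness and compact supports. It conjugates the continued resolvents, so the resonances agree.

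Conversely, let $M_i=\Gamma_i\backslash\HH$ be isoresonant. Fix two distinct lines $L_0,L_1\in\B_1$, and put
$$\mathcal S_i=\{\Gamma_ih\in\Gamma_i\backslash G:\ hL_0,\ hL_1\in\B_i\},\qquad\Gamma_i^h=h^{-1}\Gamma_ih.$$
The set $\mathcal S_i$ is finite, because $M_i$ has finitely many orthogeodesics of a given length. We claim that
\begin{equation}\label{eq:key}
\sum_{\Gamma_1h\in\mathcal S_1}\one_{\Gamma_1^h}(g)=\sum_{\Gamma_2h\in\mathcal S_2}\one_{\Gamma_2^h}(g)\qquad\text{for all }g\in G\text{ with }gL_0\ne L_1 .
\end{equation}
The $i$-th side counts the cosets $\Gamma_ih$ for which $h$ carries the triple $(L_0,L_1,g)$ to a configuration of $M_i$. Suppose that one side is nonzero. Then the triple has invariants $(d,d',z,z')$. Its stabilizer in $G^+$ is trivial. So the cosets with $h\in G^+$ correspond to the classes of configurations with these invariants, and the other cosets correspond to those with invariants $(d,d',-z,-z')$. By \eqref{eq:sym}, the total is $N_i(\alpha,\beta;z,z')$ if $d\ne d'$, and twice this number if $d=d'$. Now \eqref{eq:key} follows from Proposition \ref{prop:N}.

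Next we prove commensurability. Write $H\preceq H'$ if $H\cap H'$ has finite index in $H$; this relation is transitive. Let $H$ be a group occurring on one side of \eqref{eq:key}. The set $\{g\in H:gL_0=L_1\}$ is empty or a coset of the cyclic stabilizer of $L_0$, which has infinite index. By \eqref{eq:key}, the rest of $H$ is covered by the groups on the other side. Neumann's lemma shows that $H\preceq H'$ for one of them.

Among the finitely many groups in \eqref{eq:key}, choose one that is maximal for $\preceq$. It is then commensurable with a group on the other side. After replacing $\Gamma_1$ and $\Gamma_2$ by conjugates, we may assume that these two groups are $\Gamma_1$ and $\Gamma_2$ themselves. This only reindexes the sums in \eqref{eq:key}. The two groups now have the same limit set $\Lambda$, and $\B_1=\B_2$.

Let $\Gamma^*$ be the stabilizer of $\Lambda$ in $G$. It permutes the lines of $\B_1$, so $\Gamma_i\backslash\Gamma^*\subset\mathcal S_i$. Hence $\Gamma_i$ has finite index in $\Gamma^*$, and $\Gamma^*$ is discrete. For $g\in\Gamma^*$, the terms of \eqref{eq:key} with $h\in\Gamma^*$ add up to the permutation characters $\chi_1(g)$ and $\chi_2(g)$ of $\Gamma_1\backslash\Gamma^*$ and $\Gamma_2\backslash\Gamma^*$.

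Consider a term with $h\notin\Gamma^*$. Then $\Gamma^*\cap\Gamma_i^h$ has infinite index in $\Gamma^*$. Otherwise $\Gamma_1\preceq\Gamma_i^h$, so these groups are commensurable by maximality. Their limit sets $\Lambda$ and $h^{-1}\Lambda$ would then agree, which means that $h\in\Gamma^*$.

It follows that $\chi_1=\chi_2$ on $\Gamma^*$, outside a finite union of cosets of subgroups of infinite index. Both characters are constant on the cosets of a normal subgroup of finite index. By Neumann's lemma, none of these cosets is contained in the exceptional set. Therefore $\chi_1=\chi_2$ everywhere, and $\Gamma_1,\Gamma_2$ are almost conjugate in $\Gamma^*$.
\end{proof}

The group $\Gamma^*$ in the proof is determined by either surface alone. This gives a description of the whole isoresonant set.

\begin{corollary}\label{cor:class}
Let $M=\Gamma\backslash\HH$ be a surface, and let $\Gamma^*\subset G$ be the stabilizer of its limit set. The isometry classes of surfaces isoresonant to $M$ correspond bijectively to the conjugacy classes of subgroups of $\Gamma^*$ that are almost conjugate to $\Gamma$. In particular, $M$ is determined by its resonances if $\Gamma$ is normal in $\Gamma^*$ or has index at most $6$.
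\end{corollary}

\begin{proof}
By the proof of Theorem \ref{thm:main}, every surface isoresonant to $M$ comes from such a subgroup. Conversely, each element of such a subgroup is conjugate to an element of $\Gamma$. The subgroup is therefore torsion free and contained in $G^+$, and it defines a surface isoresonant to $M$. An element of $G$ conjugating one of these subgroups to another preserves the limit set, so it lies in $\Gamma^*$. Finally, almost conjugate subgroups are conjugate if one of them is normal, or if their index is at most $6$ \cite{Per}.
\end{proof}

All these subgroups contain the kernel of the action of $\Gamma^*$ on $\Gamma\backslash\Gamma^*$. They can therefore be listed inside one finite permutation group.

\begin{corollary}\label{cor:length}
Let $Y_1,Y_2$ be compact, connected, orientable hyperbolic surfaces with nonempty geodesic boundary. Suppose that their primitive closed geodesics have the same lengths, with multiplicities. Then the surfaces obtained by attaching funnels form a Sunada pair. In particular, $Y_1$ and $Y_2$ have a common finite cover.
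\end{corollary}

\begin{proof}
The completed surfaces $M_1,M_2$ have no cusps and have the same Selberg zeta function $Z(s)$. By \cite{BJP},
$$Z(s)=e^{Q(s)}\,G_\infty(s)^{-\chi(M_i)}\,P_i(s),$$
where $G_\infty$ is a fixed entire function whose zeros are the non-positive integers. Put $e=\chi(M_1)-\chi(M_2)$. By Theorem \ref{thm:split}, the quotient of the two determinants $\det(I+\cos(\pi s)K_i(s))$ equals $G_\infty(1-s)^{e}$ times a function without zeros or poles for large real $s$. Both determinants tend to $1$ as $s\to+\infty$, by \eqref{eq:bound} with $a<0$. Hence $e=0$. The surfaces are therefore isoresonant, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
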